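# The corona theorem fails on the infinite polydisc, and the cluster value problem has a negative answer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the corona theorem fails for $H^\infty(B_{c_0})$, and that the corona constants of the polydiscs $\mathbb D^n$ grow at least exponentially in $n$. We also answer the cluster value problem for Banach spaces in the negative: the cluster value theorem holds for $C(K)$ if and only if $K$ is scattered. Finally, we prove the cluster value theorem for $H^\infty(B_{\ell_2})$, and show that it fails for certain arbitrarily small renormings of $\ell_2$.

## 1. Introduction

Let $B_X$ be the open unit ball of a complex Banach space $X$. Let $\mathcal A$ be either $H^\infty(B_X)$ or $A_u(B_X)$, the uniform closure of the continuous polynomials. The *corona theorem* for $\mathcal A$ asserts that the point evaluations are dense in the spectrum of $\mathcal A$. Equivalently, $f_1,\dots,f_l$ generate the unit ideal whenever $\max_j|f_j|$ is bounded away from zero.

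For $z\in\overline B_{X^{**}}$, the fiber $M_z(\mathcal A)$ consists of the characters $\varphi$ with $\varphi|_{X^*}=z$. The cluster set $Cl(f,z)$ consists of the limits of $f$ along nets in $B_X$ converging weak-star to $z$. The *cluster value theorem* asserts that
$$Cl(f,z)=\{\varphi(f):\varphi\in M_z(\mathcal A)\}\qquad(f\in\mathcal A,\ z\in\overline B_{X^{**}}).$$
The inclusion $\subset$ always holds, and the corona theorem implies equality. The *cluster value problem* [2] asks whether equality holds for every $X$. It is the question behind the study of cluster sets by Alves and Carando [1], which was the starting point of this paper.

### Previous results

For the disc, the cluster value theorem is due to Schark [19] and the corona theorem to Carleson [4]. The corona theorem fails on some Riemann surfaces (Cole, see [6]) and on some smooth pseudoconvex domains (Sibony [20]). To my knowledge, no counterexample was known on the ball of any Banach space. For balls and polydiscs of a fixed dimension $n\ge2$ the problem is generally regarded as open; see [21] for a recent account of the corona problem in several variables.

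McDonald [14] proved the cluster value theorem for finite-dimensional Euclidean balls. Aron, Carando, Gamelin, Lassalle and Maestre [2] proved it for $H^\infty(B_{c_0})$ and $A_u(B_{\ell_2})$, leaving open the case $H^\infty(B_{\ell_2})$. Johnson and Ortega Castillo [9, §3] proved it for both algebras when $X=C(K)$ with $K$ scattered, leaving open the other $C(K)$ spaces. They also reduced the separable problem to $\ell_1$-sums of finite-dimensional spaces [10]. A more general positive statement in [3] is discussed below.

### New results

Let $C_n(\delta)\in(0,\infty]$ be the infimum of the numbers $M$ with the following property: whenever $f_1,f_2\in H^\infty(\mathbb D^n)$ satisfy $\delta\le\max(|f_1|,|f_2|)\le1$, the equation $f_1g_1+f_2g_2=1$ has a holomorphic solution with $\|g_1\|,\|g_2\|\le M$.

**Theorem A.** *Let $0<\delta<1$.*

1. *There is $c=c(\delta)>0$ such that $C_n(\delta)\ge e^{cn}$ for all large $n$.*
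2. *Let $X$ be $c_0$ or any infinite-dimensional $C(K)$ space. There are $f_1,f_2\in H^\infty(B_X)$ with $\delta\le\max(|f_1|,|f_2|)\le1$ that generate a proper ideal.*

Thus the corona theorem fails on the infinite polydisc $B_{c_0}$. By [2], it is strictly stronger than the cluster value theorem. Recall that $H^\infty(B_{c_0})$ is also the algebra of bounded Dirichlet series [7].

**Theorem B.** *Let $K$ be a compact Hausdorff space that is not scattered, let $X=C(K)$, and let $\eta>0$. There are a polynomial $f$ with $\|f\|_{B_X}\le1$ and a character $\varphi\in M_0(H^\infty(B_X))$ such that*
$$Cl(f,0)\subset\eta\mathbb D,\qquad|\varphi(f)|>1-\eta.$$

Together with [9], this shows that for either algebra **the cluster value theorem holds for $C(K)$ if and only if $K$ is scattered**. In particular it fails for $C[0,1]$, $\ell_\infty$ and $L_\infty[0,1]$.

**Theorem C.**

1. *The cluster value theorem holds for $H^\infty(B_{\ell_2})$.*
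2. *For every $\varepsilon\in(0,1)$ there is a renorming $X$ of $\ell_2$, with $(1-\varepsilon)B_{\ell_2}\subset B_X\subset(1+\varepsilon)B_{\ell_2}$, for which it fails for both algebras. It fails at the origin, for a $2$-homogeneous polynomial.*

These results do not decide whether $C_n(\delta)$ is finite for a fixed $n\ge2$. Nor do they decide the corona problem for $B_{\ell_2}$.

### A conflict with the literature

Theorem 1.1 of [3] states that the cluster value theorem holds for $A_u(B_X)$ whenever $X^*$ has the bounded approximation property. Theorems B and C(2) are counterexamples to that statement.

The gap is in the implication (ii)⇒(iii) of [3, Lemma 2.2] (numbering of the arXiv version). Condition (ii) requires a lower bound on *every* bounded set, but it is applied after the bound has been checked on only one set. Indeed, (iii) fails already when $X=\mathbb C$, the bounded set is the unit circle and $z=0$. Our results do not conflict with the weaker conclusion (i) of that lemma, in which the cluster set is taken in a larger bounded set.

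### Method and notation

We construct holomorphic functions $G$ and $\Lambda$ on large polydiscs such that $|G|\approx1$ forces $|\Lambda|\approx1$. We then construct random points, indexed by $\lambda\in\mathbb T$, whose holomorphic moments extend analytically to $\lambda\in\mathbb D$. By the law of large numbers they behave like the boundary of an analytic disc. At the centre of this disc, $G\approx1$ but $\Lambda=0$. Averaging over the branches of a root is in the spirit of Cole's example.

We write $m$ for normalized Lebesgue measure on $\mathbb T$ and $A(\mathbb D^n)$ for the polydisc algebra. We use repeatedly that $a\mapsto\int a\,dm=a(0)$ is multiplicative on $A(\mathbb D)$. For $w\in\mathbb D$ put
$$b_w(\zeta)=\frac{\zeta-w}{1-\bar w\zeta}.$$

## 2. A function whose near-maximum points are rigid

Fix $0<\varepsilon\le1/4$ and put $r=1-\varepsilon$. For $u,v,x,y\in\overline{\mathbb D}$ define
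$$k(u)=\frac2{(1+ru)^2},\qquad s(u)=\frac2{1-r^2}\,\frac{1-ru}{1+ru},\qquad Q=\frac{x(u+v)+y(u-v)}{2\sqrt2}.$$
Here $Q$ is the bilinear form of Clauser, Horne, Shimony and Holt [5]. We have $|k|\le2\varepsilon^{-2}$ and
$$\operatorname{Re}s(u)=\frac{1-r^2|u|^2}{1-r^2}\,|k(u)|\ \ge\ |k(u)|\ \ge\ \tfrac12.\tag{1}$$
We also have
$$|Q|\le\tfrac{15}{16}-\tfrac1{16}\operatorname{Re}(u^2\bar v^2).\tag{2}$$
To see this, put $d=|u^2-v^2|$. Then
$$|Q|^2\le\tfrac18\big(|u+v|+|u-v|\big)^2\le\tfrac12+\tfrac d4,\qquad d\le1+\tfrac{d^2}4\le\tfrac32-\tfrac12\operatorname{Re}(u^2\bar v^2),$$
and (2) follows from $|Q|\le(1+|Q|^2)/2$.

Now let $u,v,x,y$ be measurable $\overline{\mathbb D}$-valued functions on a probability space, and let $\langle\cdot\rangle$ denote the integral. Put
$$S_u=\langle s(u)\rangle,\qquad S_v=\langle s(v)\rangle,\qquad P=\langle k(u)k(v)Q(u,v,x,y)\rangle,$$
$$G=\frac{16P}{(1+S_u)^2(1+S_v)^2},\qquad\Lambda=\langle u^2\rangle.\tag{3}$$
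Call $u$ and $v$ *nearly independent* if, for all $g,h\in C(\overline{\mathbb D})$,
$$\big|\langle g(u)h(v)\rangle-\langle g(u)\rangle\langle h(v)\rangle\big|\le\frac{\varepsilon^5}{64}\,\|g\|_\infty\|h\|_\infty.$$

**Lemma 1.** *There are absolute constants $C,\tau_0>0$ with the following property. If $u,v$ are nearly independent, then $|G|\le1+\varepsilon$. If moreover $|G|\ge1-\tau$, where $\varepsilon\le\tau\le\tau_0$, then for some $\omega\in\mathbb T$,*
$$\langle|u^2-\omega|\rangle\le C\sqrt\tau,\qquad|2\langle u\rangle-1-\omega|\le C\sqrt\tau.\tag{4}$$
*In particular, $|\Lambda|\ge1-C\sqrt\tau$.*

*Proof.* All implied constants in this proof are absolute. Put
$$\alpha_u=\langle|k(u)|\rangle,\qquad\beta_u=\langle|k(u)|u^2\rangle,\qquad\theta_u=\frac{4\alpha_u}{|1+S_u|^2},$$
and similarly for $v$. By (1), $|\beta_u|\le\alpha_u\le\operatorname{Re}S_u$, so
$$\theta_u\le\frac{4\operatorname{Re}S_u}{|1+S_u|^2}=1-\left|\frac{S_u-1}{S_u+1}\right|^2\le1.\tag{5}$$
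By (2) and near independence,
$$|P|\le\tfrac{15}{16}\alpha_u\alpha_v+\tfrac1{16}|\beta_u||\beta_v|+\tfrac\varepsilon{16}.$$
Therefore
$$|G|\le\theta_u\theta_v\left(\frac{15}{16}+\frac{|\beta_u|}{16\alpha_u}\right)+\varepsilon\le1+\varepsilon.$$

Suppose that $|G|\ge1-\tau$, with $\tau\ge\varepsilon$ small. Then $\theta_u\ge1-2\tau$ and $|\beta_u|\ge(1-32\tau)\alpha_u$. By (5), $S_u=1+O(\sqrt\tau)$, and hence $\alpha_u=1+O(\sqrt\tau)$. With $\omega=\beta_u/|\beta_u|$ we get $\beta_u=\omega+O(\sqrt\tau)$. Since $|k|\ge1/2$,
$$\langle|u^2-\omega|^2\rangle\le2\langle1-\operatorname{Re}(\bar\omega u^2)\rangle\le4(\alpha_u-|\beta_u|)=O(\tau).$$
This gives the first inequality in (4).

For the second, put $a=ru$ and $h=(1-a)/(1+a)$, so that $\operatorname{Re}h=(1-|a|^2)/|1+a|^2\ge0$. Then
$$\frac{2a^2}{|1+a|^2}=2a-2+\frac2{|1+a|^2}+2h-2(1-a)\operatorname{Re}h.\tag{6}$$
Indeed, $a-1+h=a(a-1)/(1+a)$, and so
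$$\frac{a^2-1}{|1+a|^2}-(a-1+h)=(a-1)\left(\frac1{1+\bar a}-\frac a{1+a}\right)=(a-1)\operatorname{Re}h.$$
Now $\langle h\rangle=\frac12(1-r^2)S_u=O(\varepsilon)$. Since $\operatorname{Re}h\ge0$, also $\langle(1-a)\operatorname{Re}h\rangle=O(\varepsilon)$. Integrating (6) gives
$$r^2\beta_u=2r\langle u\rangle-2+\alpha_u+O(\varepsilon).$$
Thus $\omega=2\langle u\rangle-1+O(\sqrt\tau)$. ∎

## 3. An analytic disc of random points

Let $\Gamma$ be a $D$-regular bipartite multigraph with $N$ vertices on each side. Attach a variable $u_i$ to each left vertex, a variable $v_j$ to each right vertex, and two variables $x_e,y_e$ to each edge. There are $n=2N(1+D)$ variables in all.

Give the edge set the uniform probability. A point of $\overline{\mathbb D}{}^n$ defines four functions on it: at an edge $e$ joining $i$ to $j$, their values are $u_i,v_j,x_e,y_e$. Thus (3) defines functions $G,\Lambda\in A(\mathbb D^n)$, both vanishing at $0$.

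For the complete bipartite graph, $u$ and $v$ are independent. More generally, by the Cauchy–Schwarz inequality, they are nearly independent at every point of $\overline{\mathbb D}{}^n$ if the second singular value of the biadjacency matrix is at most $D\varepsilon^5/64$.

For $\lambda\in\mathbb T$ define the probability measure
$$\nu_\lambda=\sum_{t^2=\lambda}\frac{1+\operatorname{Re}t}2\,\delta_t.$$
Its moments are
$$\int u^{2j}\,d\nu_\lambda=\lambda^j,\qquad\int u^{2j+1}\,d\nu_\lambda=\lambda^j\,\frac{1+\lambda}2\qquad(j\ge0).\tag{7}$$
So for $g\in A(\mathbb D)$, the functions $\lambda\mapsto\int g\,d\nu_{\pm\lambda}$ belong to $A(\mathbb D)$, and their value at $0$ is
$$L(g)=g(0)+\tfrac12g'(0).$$

Define a random point $Z$, with expectation $\mathbb E_\lambda$, as follows. The vertex variables are independent, each $u_i$ has law $\nu_\lambda$, and each $v_j$ has law $\nu_{-\lambda}$. For an edge $e$ joining $i$ to $j$, set
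$$x_e=\frac{u_i+v_j}{\sqrt2},\qquad y_e=\frac{v_j-u_i}{\sqrt2}.$$
Since $v_j^2=-u_i^2$, we have $Z\in\mathbb T^n$. Moreover,
$$Q(u_i,v_j,x_e,y_e)=u_iv_j,\qquad\Lambda(Z)=\lambda.\tag{8}$$

We use the moment form of the bounded differences inequality [13]. If a function $V$ of independent variables changes by at most $c_i$ when only the $i$th variable changes, then
$$\big(\mathbb E|V-\mathbb EV|^q\big)^{1/q}\le C\Big(q\sum c_i^2\Big)^{1/2}\qquad(q\ge1),\tag{9}$$
where $C$ is an absolute constant.

**Lemma 2.** *(a) For every $g\in A(\mathbb D^n)$, the function $\lambda\mapsto\mathbb E_\lambda g(Z)$ belongs to $A(\mathbb D)$.*

*(b) There are $\gamma\in A(\mathbb D)$ and $C_\varepsilon<\infty$, depending only on $\varepsilon$, such that*
$$\big(\mathbb E_\lambda|G(Z)-\gamma(\lambda)|^q\big)^{1/q}\le C_\varepsilon\sqrt{q/N}\qquad(\lambda\in\mathbb T,\ q\ge1).\tag{10}$$
*Furthermore, $\|\gamma\|\le1+\varepsilon$ and $\gamma_0:=\gamma(0)\in[1-2\varepsilon,1]$.*

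*Proof.* (a) A polynomial in $Z$ is a polynomial in the vertex variables. By independence and (7), its expectation is a polynomial in $\lambda$. Polynomials are dense in $A(\mathbb D^n)$.

(b) Put $p(u)=uk(u)$. By (8),
$$\mathbb E_\lambda P=\int p\,d\nu_\lambda\int p\,d\nu_{-\lambda},\qquad\mathbb E_\lambda S_u=\int s\,d\nu_\lambda,\qquad\mathbb E_\lambda S_v=\int s\,d\nu_{-\lambda}.$$
These functions belong to $A(\mathbb D)$ and do not depend on $\Gamma$. The last two have nonnegative real part on $\mathbb T$, hence on $\overline{\mathbb D}$. Therefore
$$\gamma(\lambda)=\frac{16\,\mathbb E_\lambda P}{(1+\mathbb E_\lambda S_u)^2(1+\mathbb E_\lambda S_v)^2}$$
belongs to $A(\mathbb D)$. Since $L(p)=1$ and $L(s)=2/(1+r)$,
$$\gamma_0=\left(\frac{2+2r}{3+r}\right)^4=\left(1-\frac\varepsilon{4-\varepsilon}\right)^4\in[1-2\varepsilon,1].$$

Each vertex meets a fraction $1/N$ of the edges. So changing one of the $2N$ independent variables changes $P$, $S_u$ and $S_v$ by $O_\varepsilon(1/N)$. The expression for $G$ in (3) is Lipschitz on the set $\{|P|\le4\varepsilon^{-4},\ \operatorname{Re}S_u\ge0,\ \operatorname{Re}S_v\ge0\}$. Hence (9) gives (10).

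Finally, take complete bipartite graphs and let $N\to\infty$. Lemma 1 and (10) give $\|\gamma\|\le1+\varepsilon$. ∎

**Lemma 3.** *Let $f_1,\dots,f_l\in H^\infty(B_X)$. Suppose that for every $\eta>0$ there are a graph $\Gamma$ as above, a continuous map $\Phi:\overline{\mathbb D}{}^n\to B_X$ holomorphic in $\mathbb D^n$, and functions $a_j\in A(\mathbb D)$ with $a_j(0)=0$, such that*
$$\mathbb E_\lambda|f_j(\Phi(Z))-a_j(\lambda)|\le\eta\qquad(\lambda\in\mathbb T,\ 1\le j\le l).$$
*Then $f_1,\dots,f_l$ generate a proper ideal of $H^\infty(B_X)$.*

*Proof.* Suppose that $\sum f_jg_j=1$. By Lemma 2(a), $\int a_j(\lambda)\,\mathbb E_\lambda g_j(\Phi(Z))\,dm=0$. Hence
$$1=\sum_j\int\mathbb E_\lambda\big[(f_j(\Phi(Z))-a_j(\lambda))\,g_j(\Phi(Z))\big]\,dm.$$
This gives $1\le\eta\sum\|g_j\|$ for every $\eta>0$, which is impossible. ∎

## 4. Proof of Theorem A

Fix $\delta\in(0,1)$. We will take $\varepsilon$ small, depending only on $\delta$. Put
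$$R=1+4\varepsilon,\qquad w_0=\gamma_0/R\in[1-6\varepsilon,1-2\varepsilon],\qquad\tau=\frac{14\varepsilon}{1-\delta}.$$
If $|w-w_0|\le\varepsilon$, then $\varepsilon\le1-|w|\le7\varepsilon$. For such $w$ and for $|\zeta|\le1$, the standard estimate for pseudohyperbolic discs gives
$$|b_w(\zeta)|\le\delta\quad\Longrightarrow\quad1-|\zeta|\le\frac{1+\delta}{1-\delta}\,(1-|w|)\le\tau.\tag{11}$$

### Part (1): exponential growth

By [12], for every $D\ge3$ and every $N$ there is a $D$-regular bipartite multigraph with $N$ vertices on each side and second singular value at most $2\sqrt{D-1}$. We use these graphs, with $D=D(\varepsilon)$ so large that $2/\sqrt D\le\varepsilon^5/64$. Lemma 1 then applies at every point of $\overline{\mathbb D}{}^n$.

Put $F=G/R$, so that $|F|<1$. By (11) and Lemma 1, if $\varepsilon$ is small enough then
$$\delta\le\max\big(|\Lambda|,|b_w(F)|\big)\le1\quad\text{on }\mathbb D^n,\qquad\text{whenever }|w-w_0|\le\varepsilon.$$

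Let $C_n(\delta)<M<\infty$, and consider the quotient Banach algebra $H^\infty(\mathbb D^n)/\overline{\Lambda H^\infty(\mathbb D^n)}$. For $|w-w_0|\le\varepsilon$, the class of $b_w(F)$ has an inverse of norm at most $M$. Hence the class of $F-w$ has an inverse of norm at most $M/\varepsilon$. Cauchy's estimates for the resolvent give
$$\|(F-w_0)^{-q}\|\le M\varepsilon^{-q}\qquad(q=1,2,\dots)$$
in the quotient. So for each $q$ there are $g,h\in H^\infty(\mathbb D^n)$ with
$$\|g\|\le2M\varepsilon^{-q},\qquad\|1-(F-w_0)^qg-\Lambda h\|\le\tfrac12.$$

Evaluate at $\rho Z$, where $0<\rho<1$, and apply $\int\mathbb E_\lambda(\cdot)\,dm$. The term $\Lambda h$ contributes $0$, by Lemma 2(a) and the identity $\Lambda(\rho Z)=\rho^2\lambda$. By the binomial theorem, Lemma 2(a) and the multiplicativity of $m$,
$$\int\mathbb E_\lambda\big[(F(\rho Z)-w_0)^qg(\rho Z)\big]\,dm=\int\mathbb E_\lambda\big[(F(\rho Z)-\gamma(\lambda)/R)^qg(\rho Z)\big]\,dm.$$
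The left side has modulus at least $1/2$. On the right, bound $|g|$ by $\|g\|$, let $\rho\to1$ and use (10). This gives
$$\frac12\le2M\left(\frac{C_\varepsilon}\varepsilon\sqrt{\frac qN}\right)^q.$$
For large $N$, the choice $q=\lfloor\varepsilon^2N/(4C_\varepsilon^2)\rfloor$ yields $M\ge2^{q-2}$.

Since $n=2N(1+D)$ with $D$ depending only on $\delta$, this is an exponential lower bound along an arithmetic progression of dimensions. Adding dummy variables shows that $C_n(\delta)$ is nondecreasing in $n$, so the bound holds for all large $n$. ∎

### Part (2): the infinite polydisc

Let $G_N,\Lambda_N$ be the functions attached to the complete bipartite graph with $N$ vertices on each side. Split the coordinates of $z\in\ell_\infty$ into a single coordinate $z_0$ and disjoint blocks $z^{(N)}$ of size $2N+2N^2$, for $N\ge1$.

Choose points $\zeta_N\in\mathbb T$ with pairwise disjoint neighbourhoods $U_N$ in $\overline{\mathbb D}$. Choose integers $d_N\ge N$ so large that
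$$\phi_N(t)=\Big(\frac{1+\bar\zeta_Nt}2\Big)^{d_N}$$
satisfies $|\phi_N|\le\varepsilon2^{-N}$ on $\overline{\mathbb D}\setminus U_N$. On $B_{\ell_\infty}$ define
$$\mathbf G(z)=\sum_N\phi_N(z_0)\,G_N(z^{(N)}),\qquad\mathbf\Lambda(z)=\sum_N\phi_N(z_0)\,\Lambda_N(z^{(N)}).$$
Both series converge uniformly where $|z_0|\le\rho<1$, so both functions are holomorphic.

For each $z$ there is an index $N$ with $\sum_{N'\ne N}|\phi_{N'}(z_0)|\le\varepsilon$. Hence $|\mathbf G|\le(1+\varepsilon)^2<R$ and $|\mathbf\Lambda|\le1+\varepsilon$. Put
$$f_1=\frac{\mathbf\Lambda}{1+\varepsilon},\qquad f_2=b_{w_0}(\mathbf G/R).$$

Suppose that $|f_2(z)|\le\delta$. By (11), $|\mathbf G(z)|\ge1-\tau$. For the index $N$ above, this gives $|\phi_N(z_0)G_N(z^{(N)})|\ge1-3\tau$. Hence $|G_N(z^{(N)})|\ge1-3\tau$ and $|\phi_N(z_0)|\ge1-4\tau$. By Lemma 1, $|f_1(z)|\ge1-O(\sqrt\tau)$. So for small $\varepsilon$,
$$\delta\le\max(|f_1|,|f_2|)\le1\quad\text{on }B_{\ell_\infty}.$$

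We now apply Lemma 3 with $X=c_0$. For $z\in\overline{\mathbb D}{}^{2N+2N^2}$, let $\Phi(z)$ have zeroth coordinate $\rho\zeta_N$, $N$th block $\rho z$, and all other blocks zero. Since $G_{N'}(0)=\Lambda_{N'}(0)=0$ for every $N'$, we have, uniformly as $\rho\uparrow1$,
$$f_1\circ\Phi\to\frac{\Lambda_N}{1+\varepsilon},\qquad f_2\circ\Phi\to b_{w_0}(G_N/R).$$
Choose $N$ large and then $\rho$ close to $1$. By (8) and (10), the hypothesis of Lemma 3 holds with
$$a_1(\lambda)=\frac\lambda{1+\varepsilon},\qquad a_2(\lambda)=b_{w_0}(\gamma(\lambda)/R).$$
Thus $f_1,f_2$ generate a proper ideal of $H^\infty(B_{c_0})$.

Finally, an infinite compact Hausdorff space $K$ contains a sequence of disjoint nonempty open sets. Choose a point and a bump function in each. This gives linear contractions $J:c_0\to C(K)$ and $T:C(K)\to\ell_\infty$ such that $TJ$ is the inclusion. The functions $f_1\circ T,f_2\circ T$ satisfy the same bounds. They generate a proper ideal, since a solution of their Bézout equation, composed with $J$, would give a solution on $B_{c_0}$. ∎

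## 5. Proof of Theorem B

The second inequality in (4) allows us to replace $\Lambda$ by a linear functional. To obtain a character over the origin, we first recentre the variables.

**Step 1: recentring.** Write $\overline{\mathbb E}=\int\mathbb E_\lambda(\cdot)\,dm$. By independence and multiplicativity, $\overline{\mathbb E}[g(u_i)h(v_j)]=L(g)L(h)$ for $g,h\in A(\mathbb D)$. For real $c\in(-1,1)$ we have $b_c(\zeta)=-c+(1-c^2)(\zeta+c\zeta^2+\cdots)$. Hence
$$\overline{\mathbb E}\,b_c(u_i)=\overline{\mathbb E}\,b_c(v_j)=-c+\frac{1-c^2}2,\qquad\overline{\mathbb E}\,b_c(x_e)=-c+(1-c^2)\Big(\frac1{\sqrt2}+\frac c4\Big),$$
and $\overline{\mathbb E}\,y_e=0$. The first expression vanishes at $c_1=\sqrt2-1$. The second vanishes at some $c_3\in(-1,1)$, by the intermediate value theorem. Put
$$\psi_1=\psi_2=b_{c_1},\qquad\psi_3=b_{c_3},\qquad\psi_4=\mathrm{id}.$$
Then $\psi_1(u_i)$, $\psi_2(v_j)$, $\psi_3(x_e)$ and $\psi_4(y_e)$ all have $\overline{\mathbb E}$-mean zero.

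**Step 2: the function.** Since $K$ is not scattered, it carries an atomless regular Borel probability measure $\sigma$ [16]. Partition $K$ into Borel sets $K_1,\dots,K_4$ of measure $1/4$. Put $\Omega_1=\Omega_2=[0,1]$ and $\Omega_3=\Omega_4=[0,1]^2$. As $\sigma$ is atomless, there are measurable maps $\pi_l:K_l\to\Omega_l$ carrying $4\sigma|_{K_l}$ to Lebesgue measure. Define conditional expectations $\Pi_l:L_\infty(\sigma)\to L_\infty(\Omega_l)$ by
$$\int_E\Pi_lh=4\int_{\pi_l^{-1}(E)}h\,d\sigma.$$
They are contractions for the $L_\infty$ norms and are bounded for the $L_1$ norms.

For $\|h\|_\infty\le1$, let $\mathcal G(h)$ be the number $G$ in (3) computed from the following functions of $(t_1,t_2)\in[0,1]^2$:
$$u=\psi_1^{-1}(\Pi_1h(t_1)),\quad v=\psi_2^{-1}(\Pi_2h(t_2)),\quad x=\psi_3^{-1}(\Pi_3h(t_1,t_2)),\quad y=\Pi_4h(t_1,t_2).$$
The integrands defining $P,S_u,S_v$, composed with the maps $\psi_l^{-1}$, are holomorphic near $\overline{\mathbb D}{}^4$. Also $|1+S_u|,|1+S_v|\ge1$. So $\mathcal G$ is holomorphic on the open ball of $L_\infty(\sigma)$, and it is Lipschitz on the closed ball for the $L_1(\sigma)$ norm. In particular, it defines an element of $A_u(B_X)$. Since $u$ and $v$ are independent, Lemma 1 applies.

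**Step 3: the cluster set.** Consider the linear functional
$$\ell(h)=\int_0^1\Pi_1h=\langle\psi_1(u)\rangle.$$
Since $1-c_1^2=2c_1$,
$$\psi_1(u)=\frac{(u-c_1)(1+c_1u)}{1-c_1^2u^2}=\frac{c_1(2u-1+u^2)}{1-c_1^2u^2}.$$
If $|\mathcal G(h)|\ge1-\tau$ with $\varepsilon\le\tau\le\tau_0$, then (4) gives
$$\ell(h)=\frac{2c_1\omega}{1-c_1^2\omega}+O(\sqrt\tau).$$
The main term has modulus at least $2c_1/(1+c_1^2)=1/\sqrt2$. Fix an absolute constant $\tau>0$ so small that this forces $|\ell(h)|\ge1/2$. Since $\ell\to0$ along weakly null nets,
$$Cl(\mathcal G,0)\subset(1-\tau)\overline{\mathbb D}\qquad\text{for every }\varepsilon\le\tau.\tag{12}$$

**Step 4: the fiber.** Let $\Xi\subset C(K)^*$ be a finite set of measures. We claim that $\Xi$ and $\mathcal G-\gamma_0$ generate a proper ideal of $H^\infty(B_X)$.

Put $\mu=\sum_{\xi\in\Xi}|\xi|$. Choose a $\sigma$-null Borel set $E_0$ such that $\kappa=\mu|_{K\setminus E_0}$ is absolutely continuous with respect to $\sigma$.

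Divide $\Omega_1,\Omega_2$ into $N$ equal intervals and $\Omega_3,\Omega_4$ into the corresponding $N^2$ squares. Pull these cells back to $K$ and remove $E_0$. We obtain disjoint Borel sets $E_1,\dots,E_n$, where $n=2N+2N^2$, indexed by the variables of the complete bipartite graph. Let $l(j)\in\{1,2,3,4\}$ be the type of the $j$th variable, and put
$$\Phi_0(z)=\sum_{j=1}^n\psi_{l(j)}(z_j)\,1_{E_j}\qquad(z\in\overline{\mathbb D}{}^n).$$
By construction, $\mathcal G(\Phi_0(z))=G_N(z)$.

By regularity and Urysohn's lemma, there are continuous functions $e_j:K\to[0,1]$ with disjoint supports such that $\sum_j\|e_j-1_{E_j}\|_{L_1(\sigma+\mu)}\le1/N$. Then
$$\Phi(z)=\Big(1-\frac1N\Big)\sum_{j=1}^n\psi_{l(j)}(z_j)\,e_j$$
maps $\overline{\mathbb D}{}^n$ into $B_X$, and $\|\Phi(z)-\Phi_0(z)\|_{L_1(\sigma+\mu)}=O(1/N)$ uniformly in $z$. By (10),
$$\sup_\lambda\mathbb E_\lambda\big|(\mathcal G-\gamma_0)(\Phi(Z))-(\gamma(\lambda)-\gamma_0)\big|\to0\qquad(N\to\infty).$$

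For $\xi\in\Xi$ we have $\xi(\Phi(Z))=V+O(1/N)$, where
$$V=\sum_j\xi(E_j)\,\psi_{l(j)}(Z_j).$$
The function $\lambda\mapsto\mathbb E_\lambda V$ belongs to $A(\mathbb D)$, and it vanishes at $0$ by Step 1.

For each vertex, let $W$ be the union of the cells belonging to that vertex or to its edges. Then $\sigma(W)=3/(4N)$, and changing the variable at that vertex changes $V$ by at most $2\kappa(W)$. Each cell lies in at most two of the sets $W$. By (9) and absolute continuity,
$$\mathbb E_\lambda|V-\mathbb E_\lambda V|^2\le C'\sum_W\kappa(W)^2\le2C'\|\kappa\|\max_W\kappa(W)\to0,$$
uniformly in $\lambda$. Lemma 3 now proves the claim.

Since $\Xi$ was arbitrary, $X^*$ and $\mathcal G-\gamma_0$ generate a proper ideal. Hence there is $\varphi\in M_0(H^\infty(B_X))$ with
$$\varphi(\mathcal G)=\gamma_0\ge1-2\varepsilon.$$

**Step 5: conclusion.** Choose an integer $d\ge1$ with $(1-\tau)^d<\eta$. Then choose $\varepsilon\le\tau$ with $\big(\frac{1-2\varepsilon}{1+\varepsilon}\big)^d>1-\eta$. The function $(\mathcal G/(1+\varepsilon))^d$ lies in the closed unit ball of $A_u(B_X)$. By (12) and Step 4, it satisfies both conclusions of the theorem. So does any sufficiently close polynomial of norm at most $1$. ∎

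## 6. Proof of Theorem C(1)

We use the following classical result ([15]; see also [18, Chapter VII]). If $\Omega$ is a finite-dimensional Euclidean ball and $q\ge1$, there is a bounded linear operator $T_q$ from the $\bar\partial$-closed forms in $L^\infty_{0,q}(\Omega)$ to $L^\infty_{0,q-1}(\Omega)$ such that $\bar\partial T_q\alpha=\alpha$. Derivatives are taken in the sense of distributions.

Let $B=B_{\ell_2}$, $x_0\in\overline B$ and $f\in H^\infty(B)$. After subtracting a constant from $f$, it suffices to show that $0\notin Cl(f,x_0)$ implies $\varphi(f)\ne0$ for all $\varphi\in M_{x_0}(H^\infty(B))$.

If $0\notin Cl(f,x_0)$, there are an orthogonal decomposition $\ell_2=\mathbb C^d\oplus Y$ and a number $c>0$ such that
$$|f(z,w)|\ge c\qquad\text{for }(z,w)\in B,\ |z-a|<c,$$
where $a$ is the projection of $x_0$ to $\mathbb C^d$. Characters in the fiber annihilate each $z_j-a_j$. So it is enough to solve
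$$fg_0+\sum_{j=1}^d(z_j-a_j)g_j=1\quad\text{in }H^\infty(B).\tag{13}$$

**Step 1: making $Y$ a parameter space.** Let $\Omega$ be the unit ball of $\mathbb C^{d+1}$, with coordinates $(z,t)$. Define
$$F(z,t,y)=f(z,ty)\qquad\text{on }\Omega\times B_Y.$$
Let $W^q$ be the Banach space of forms $\alpha\in L^\infty_{0,q}(\Omega)$ with $\bar\partial\alpha$ bounded, under the graph norm. Let $\mathcal W^q$ be the space of bounded holomorphic maps $B_Y\to W^q$. By the Leibniz rule, $\mathcal W^q$ is a module over the algebra $\mathcal W^0$.

Applying $T_q$ for each $y$ shows that the complex $(\mathcal W^q,\bar\partial)$ is exact in positive degrees. Its kernel in degree zero is $H^\infty(B_Y;H^\infty(\Omega))$, which equals $H^\infty(\Omega\times B_Y)$ by Cauchy's estimates.

Choose $\chi\in C_c^\infty(\{|z-a|<c\})$ equal to $1$ near $a$. Put
$$h_0=\frac{\chi(z)}F,\qquad h_j=(1-\chi(z))\,\frac{\overline{z_j-a_j}}{|z-a|^2}\quad(1\le j\le d),$$
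where $h_0$ is extended by zero off the support of $\chi$. These functions lie in $\mathcal W^0$; note that $\bar\partial h_0=\bar\partial\chi/F$. They satisfy $Fh_0+\sum(z_j-a_j)h_j=1$.

**Step 2: the Koszul complex.** We follow Hörmander [8]. Put $\mathcal K^{p,q}=\bigwedge^p\mathbb C^{d+1}\otimes\mathcal W^q$. Let $\iota$ be contraction with $(F,z_1-a_1,\dots,z_d-a_d)$, and let $h=(h_0,\dots,h_d)$. Then $\iota^2=0$, $\iota$ commutes with $\bar\partial$, and $\iota(h\wedge\alpha)+h\wedge\iota\alpha=\alpha$.

We claim that if $\alpha\in\mathcal K^{p,q}$ and $\iota\alpha=\bar\partial\alpha=0$, then $\alpha=\iota\beta$ for some $\beta\in\mathcal K^{p+1,q}$ with $\bar\partial\beta=0$. This is trivial for $q>d+1$, and we argue by downward induction on $q$.

Put $\beta_0=h\wedge\alpha$, so that $\iota\beta_0=\alpha$. Both $\iota$ and $\bar\partial$ annihilate $\bar\partial\beta_0$. By induction, $\bar\partial\beta_0=\iota\beta_1$ with $\bar\partial\beta_1=0$. By exactness, $\beta_1=\bar\partial\beta_2$. Then $\beta=\beta_0-\iota\beta_2$ proves the claim.

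Taking $\alpha=1$, we obtain $H_0,\dots,H_d\in H^\infty(\Omega\times B_Y)$ with
$$FH_0+\sum_{j=1}^d(z_j-a_j)H_j=1.$$

**Step 3: descent to $B$.** The data are invariant under $(z,t,y)\mapsto(z,\zeta t,\bar\zeta y)$ for $\zeta\in\mathbb T$. After averaging, we may assume that the $H_j$ are invariant too. In the expansion $H_j=\sum_kt^kH_{j,k}(z,y)$, each $H_{j,k}$ is then $k$-homogeneous in $y$. Hence
$$g_j(z,w)=H_j(z,t,w/t),\qquad\|w\|<t<\sqrt{1-|z|^2},$$
does not depend on $t$. It defines a bounded function on $B$, which is holomorphic because $t$ can be chosen locally constant. These functions solve (13). ∎

## 7. Proof of Theorem C(2)

This counterexample is independent of Sections 2–5.

**Step 1: the norm.** Let $H=\ell_2(\mathbb C^2)$ and identify $\ell_2$ with $\mathbb C\oplus_2H$. Write its points as $(a,y)$, where $y=(y_i)$ and $y_i\in\mathbb C^2$. Put
$$f(a,y)=\sum_i(y_{i,1}^2+y_{i,2}^2).$$
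For $\lambda\in\mathbb T$, consider the equilateral triangle
$$\Delta_\lambda=\{(\cos\theta,\sin\theta):e^{3i\theta}=\lambda\}\subset\mathbb R^2.$$
Let $V_\lambda$ be the set of unit vectors $y\in H$ such that each $y_i$ is a nonnegative multiple of a point of $\Delta_\lambda$. These vectors are real, and $-V_\lambda=V_{-\lambda}$. Put
$$\Sigma=\{\zeta\cdot(\varepsilon\lambda,y):\ \zeta,\lambda\in\mathbb T,\ y\in V_\lambda\}.$$
Define $X$ by taking $\overline B_X$ to be the closed convex hull of $\Sigma\cup(1-\varepsilon)\overline B_{\ell_2}$. This set is balanced and satisfies the required inclusions.

**Step 2: the cluster set.** Let $y\in V_\lambda$ and $y'\in V_{\lambda'}$, and let $\vartheta\in[0,\pi]$ be the angle between $\lambda$ and $\lambda'$. Nonzero blocks $y_i,y_i'$ make an angle of at least $\vartheta/3$. So the inner product of $y$ and $y'$ is at most $\cos(\vartheta/3)$, and
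$$\|y-y'\|\ge2\sin(\vartheta/6)\ge|\lambda-\lambda'|/3.$$
We deduce that
$$|a-a'|\le9\varepsilon\,\|y-y'\|\qquad\text{for all }(a,y),(a',y')\in\Sigma.\tag{14}$$
Indeed, after a common rotation the two points can be written as $\zeta\cdot(\varepsilon\lambda,v)$ and $(\varepsilon\lambda',v')$, with $v\in V_\lambda$ and $v'\in V_{\lambda'}$. Since $-V_\lambda=V_{-\lambda}$, we may assume $\operatorname{Re}\zeta\ge0$. Put $d=\|\zeta v-v'\|$. Taking imaginary parts gives $|\operatorname{Im}\zeta|\le d$. Hence $|\zeta-1|\le\sqrt2\,d$ and $\|v-v'\|\le(1+\sqrt2)d$. Thus $|\zeta\lambda-\lambda'|\le(3+4\sqrt2)d\le9d$, which proves (14).

We claim that there is $\kappa\in(0,1)$ such that
$$(a,y)\in B_X,\ |a|<\varepsilon/2\quad\Longrightarrow\quad\|y\|\le1-\kappa.$$
Otherwise, writing convex combinations as expectations, we find finitely valued random points $(\mathbf a_k,\mathbf y_k)$ in $\Sigma\cup(1-\varepsilon)\overline B_{\ell_2}$ with
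$$|\mathbb E\mathbf a_k|<\varepsilon/2,\qquad\|\mathbb E\mathbf y_k\|\to1.$$
Since $\|\mathbf y_k\|\le1$, the variance of $\mathbf y_k$ tends to $0$, and the probability of lying in $\Sigma$ tends to $1$. Applying (14) to two independent copies shows that the variance of $\mathbf a_k$ tends to $0$. But $\mathbb E|\mathbf a_k|^2\to\varepsilon^2$, so $|\mathbb E\mathbf a_k|\to\varepsilon$. This contradiction proves the claim.

As $|f(a,y)|\le\|y\|^2$, it follows that
$$Cl(f,0)\subset(1-\kappa)^2\,\overline{\mathbb D}.\tag{15}$$

**Step 3: the fiber.** Suppose that $X^*$ and $f-1$ generate the unit ideal of $A_u(B_X)$. By density, there are $\xi_1,\dots,\xi_l\in H^*$ and polynomials $g,g_0,\dots,g_l$ such that
$$\Big|1-ag-(f-1)g_0-\sum_{j=1}^l\xi_j(y)g_j\Big|\le\frac12\quad\text{on }\overline B_X.\tag{16}$$
Let $\omega_1,\dots,\omega_N$ be independent and uniformly distributed on $\Delta_\lambda$, and put
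$$Y_\lambda=N^{-1/2}(\omega_1,\dots,\omega_N,0,\dots)\in V_\lambda.$$
For every $\lambda$ we have $\mathbb E\,\omega_i=0$ and $\mathbb E\,\omega_i\omega_i^{T}=I/2$. In particular, $\mathbb E|\xi_j(Y_\lambda)|^2\le\|\xi_j\|^2/(2N)$. Also $f(\varepsilon\lambda,Y_\lambda)=1$. So (16) gives, uniformly in $\lambda$,
$$\big|1-\varepsilon\lambda\,\mathbb Eg(\varepsilon\lambda,Y_\lambda)\big|\le\tfrac12+O(N^{-1/2}).\tag{17}$$

We now use Lindeberg's replacement method [11]. Replace the blocks of $Y_\lambda$, one at a time, by those of an independent copy of $Y_1$. At each step, expand $g$ to second order in the block being replaced, about the value zero of that block. The terms of order at most two have the same expectation before and after the replacement. The remainder is $O(N^{-3/2})$, since the third derivative of a continuous polynomial is bounded on bounded sets (see, e.g., [17]). Therefore, uniformly in $\lambda$,
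$$\mathbb Eg(\varepsilon\lambda,Y_\lambda)=\mathbb Eg(\varepsilon\lambda,Y_1)+O(N^{-1/2}).$$
The function $\mathbb Eg(\varepsilon\lambda,Y_1)$ is a polynomial in $\lambda$. Substituting it in (17) and integrating over $\mathbb T$ gives $1\le\frac12+O(N^{-1/2})$, which is false for large $N$.

Hence there is $\varphi\in M_0(A_u(B_X))$ with $\varphi(f)=1$. For $0<\rho<1$, the formula $\varphi_\rho(h)=\varphi(h(\rho\,\cdot))$ defines a character in $M_0(H^\infty(B_X))$, and $\varphi_\rho(f)=\rho^2$. Taking $\rho>1-\kappa$ and comparing with (15) shows that the cluster value theorem fails for both algebras. ∎
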